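# Robust Learning of Hidden Markov Models via Structured Matrix Approximation

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper considers learning a hidden Markov model, or any distribution on strings whose Hankel matrices have low rank, from a source that follows the model only approximately. The learner may request a random continuation of any prefix. Existing polynomial-time guarantees require the source to have low rank up to inverse-polynomial perturbations. We develop an algorithm, sequential Hankel regression (SHaR), that tolerates a constant amount of misspecification. If an arbitrary distribution replaces a fraction $\delta$ of a rank-$r$ source, SHaR returns an explicit model within total variation distance $\delta+\epsilon$ of the contaminated source. The running time is polynomial in $r$, $1/\epsilon$, the length and the alphabet size. More generally, SHaR competes, with approximation factor one, against every rank-$r$ model whose likelihood ratio to the source is polynomially bounded. As a consequence, finite automata are agnostically learnable with queries under any unknown hidden Markov input distribution.

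## 1. Introduction

Sequential data in speech, biology and language are often described by hidden Markov models (HMMs). Learning an HMM from independent samples is as hard as learning parity with noise (Mossel & Roch, 2005). When the source is itself a generative model, however, one can supply a prefix and observe how it continues. With such *conditional queries*, every HMM can be learned in polynomial time (Mahajan et al., 2023; Liu & Moitra, 2025).

These results assume that the source really has few hidden states. Suppose instead that one percent of its probability mass is arbitrary. Its Hankel matrices may then have exponential rank, and the contamination may dominate the answers at many prefixes. Moreover, a learner works through the $n$ positions one at a time, and charging the contamination at each position gives a vacuous bound. This raises the question of whether a *constant* amount of misspecification can be tolerated in polynomial time.

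We answer this question affirmatively for the contamination model of Huber (1964), and for a broader model defined by bounded likelihood ratios. The starting point is the idea behind enhanced matrix completion (Chen & Chi, 2013): lift the data to Hankel matrices, whose rank is small whatever the hidden parameters are, and relax rank to a nuclear norm. Here there is one lifted matrix per position, each exponentially large and each with its own row and column weights. SHaR repeatedly discards components that are small in the dual norms of these matrices. Such components barely affect the correlation with any admissible low-rank model, even when they carry substantial mass. The misspecification is therefore paid for only once.

## 2. Connection to Prior Art

Low-rank Hankel matrices underlie spectral learning of HMMs (Hsu et al., 2012), which needs singular value conditions, and matrix completion methods for weighted automata (Balle & Mohri, 2012). Mahajan et al. (2023) learned HMMs from exact conditional probabilities, and from conditional samples under a fidelity condition.

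The closest work is that of Liu and Moitra (2025), who removed this condition for all low-rank distributions. We borrow three ideas from them: simulating exact probabilities, using barycentric spanners, and projecting in relative entropy during generation. Golowich et al. (2025) treat a different class, defined by low rank of the logits, and allow inverse-polynomial approximation error. We know of no earlier polynomial-time guarantee for general HMMs at a constant contamination level.

Sweeping through the cuts of a tensor is standard (Cramer et al., 2010; Oseledets, 2011), and Bakshi et al. (2024) showed that it learns matrix product states agnostically. Their argument uses a Hilbert norm that factorizes across every cut. The norm needed here does not factorize, so each row requires its own regression, and a direct evaluation takes exponential time. Our main technical contribution is to carry out this weighted sweep in polynomial time (Lemmas 2 and 3).

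Our dictionaries are grown as in weak regularity (Frieze & Kannan, 1999), using Gaussian rounding for the cut norm (Alon & Naor, 2006). The outer loop follows the projected subgradient method of Gopalan et al. (2008).

Section 3 describes the model and the algorithm, and Section 4 states the guarantees. Section 5 treats automata, and Section 6 concludes. The main proof is in the Appendix.

## 3. Model and Algorithm

### 3.1 Sequence Model and Problem Setup

Let $\Sigma$ be an alphabet of size $q\ge2$. For $F:\Sigma^n\to\mathbb R$, the Hankel matrix at cut $i$ is
$$\mathcal H_i(F)=[F(ab)]_{a\in\Sigma^i,\ b\in\Sigma^{n-i}}.$$
We say that $F$ has rank at most $r$ if all these matrices do. An HMM with $r$ states has rank at most $r$, since past and future are independent given the state.

For a distribution $D$, write $D(a)$ for the probability of the prefix $a$ and $D(b|a)$ for conditional probabilities. A *conditional query* at $a$ returns an independent sample of the next symbol. At prefixes of probability zero, it may follow any fixed law.

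The learner has conditional queries to a *target* $P$ and a *reference* $P_0$, both arbitrary. The principal case is $P_0=P$. The output must be an *explicit model*: a distribution $\hat P$ whose next-symbol probabilities are computable in polynomial time without further queries.

Time is counted in real arithmetic operations, including logarithms, square roots and random draws. We write $|\cdot|$ for the Euclidean norm and $\|F\|_1=\sum_x|F(x)|$. We set $\mathrm{TV}(P,Q)=\frac12\|P-Q\|_1$ and $\operatorname{sign}(0)=0$.

### 3.2 Weights for the Lifted Matrices

The inputs are $r$, a number $K\ge1$, and $\epsilon\in(0,1/2]$.

We first simulate exact probabilities. Put $\kappa=\epsilon/(nq)$. The first time a prefix $a$ is used, estimate its next-symbol law by an empirical law $\tilde p$ of entrywise accuracy $\kappa$, and store
$$P'(o|a)=\frac{\tilde p(o)+\kappa}{1+q\kappa}. \tag{1}$$
Do the same for $P_0$, and double $K$. Within the algorithm and all lemmas, $P$, $P_0$ and $K$ denote these modified objects.

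Next draw $x^1,\dots,x^N$ independently from $P_0$. For $0\le i<n$, $a\in\Sigma^i$ and $b\in\Sigma^{n-i}$, define
$$\nu_i(b)=\frac1N\sum_{l=1}^NP_0(b|x^l_{\le i}),\qquad \pi_i(ab)=P_0(a)\nu_i(b),$$
$$\mu=\frac1n\sum_{i=0}^{n-1}\pi_i,\qquad \omega_i=\frac{\pi_i}{n\mu}\in(0,1].$$
Note that $\pi_0=\nu_0=P_0$. All conditional probabilities of these distributions can be computed efficiently.

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$. A subscript $a$ refers to $L^2(\mu(\cdot|a))$, applied to the row indexed by $a$. The size of a lifted matrix is measured by
$$\|F\|_{(i)}=\max_{u,v}\ \mathbb E_{ab\sim\pi_i}[u(a)F(ab)v(b)],$$
where $u$ and $v$ take values in $[-1,1]$. This is the dual of a nuclear norm with bounded factors.

### 3.3 Sequential Hankel Regression (SHaR)

A *dictionary* at cut $i$ is a map $v_i:\Sigma^{n-i}\to[-1,1]^m$. For $a\in\Sigma^i$, put $\phi_a(b)=\omega_i(ab)v_i(b)$. A *sweep* of a function $f$ sets $f_n=f$ and then, for $i=n-1,\dots,0$,
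$$\theta(a)=\arg\min_{\theta}\Big\{\|f_{i+1}-\theta\cdot\phi_a\|_a^2+|\theta|^2\Big\},\qquad f_i(ab)=\theta(a)\cdot\phi_a(b). \tag{2}$$
Consequently,
$$(\mu f_i)(ab)=\tfrac1nP_0(a)\nu_i(b)\,\theta(a)\cdot v_i(b), \tag{3}$$
so $\mathcal H_i(\mu f_i)$ has rank at most $m$. Lemma 3 constructs dictionaries for which $\|f_{i+1}-f_i\|_{(i)}\le\tau$, together with an approximation $\tilde f$ of $f_0$.

For a sufficiently large absolute constant $C$, set
$$\eta=\Big(\frac{\epsilon}{nqrK}\Big)^C,\quad R=2nK,\quad T=\Big\lceil\frac R{\eta^2}\Big\rceil,\quad N=\Big\lceil\frac{400n^2R^4r}{\eta^4}\Big\rceil,\quad \tau=\frac{\eta^2}{5nRrN},\quad \xi=4\sqrt{n\eta}.$$

**Algorithm 1 (SHaR).** Start from $h_1=0$. For $t=1,\dots,T$:

1. Estimate $\mathbb E_\mu h_t$ to accuracy $\eta$ by $\tilde s_t$, and put $\psi_t=\frac12\operatorname{sign}(h_t-P/\mu)+\frac12\operatorname{sign}(\tilde s_t-1)$.
2. Sweep $f=h_t-\eta\psi_t$ to obtain $\tilde f$.
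3. Let $h_{t+1}$ be $\tilde f$ clipped pointwise to $[0,KP_0/\mu]$.

Pass $Z=\mu\cdot\frac1T\sum_{t=1}^Th_t$ to the filter below.

### 3.4 Removing the Oracle

Evaluating $Z$ still requires queries, so we convert it into an explicit model. Let $V_i$ be the concatenation of the $T$ dictionaries built at cut $i$. It has $d=mT$ entries. Put
$$M=R/\xi,\qquad H=M\sqrt d,\qquad L=n\log(2/\kappa)+\log(2H/\xi^2).$$

The filter attaches to each prefix $a$ of length $i<n$ a positive function $w_a$ on $\Sigma^{n-i}$, which forecasts the rest of the string. It starts from $w_\emptyset=Z+\xi P_0$ and uses a polynomial sample size $J$.

*Prediction.* With $b'_1,\dots,b'_J\sim\nu_i(\cdot|o)$, estimate $W_a(o)=\sum_bw_a(ob)$ by
$$\tilde W_a(o)=\frac{\nu_i(o)}J\sum_{j=1}^J\frac{w_a(ob'_j)}{\nu_i(ob'_j)},\qquad\text{and set}\qquad \hat P(o|a)=\frac{\tilde W_a(o)}{\sum_{o'}\tilde W_a(o')}.$$

*Update.* If $i+1<n$, write $\nu=\nu_{i+1}$ and $V=V_{i+1}$, and define
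$$z(b)=\frac{w_a(ob)}{\tilde W_a(o)}+\xi\nu(b),\qquad w^c(b)=\nu(b)\max\{c\cdot V(b),\xi\}.$$
With $b_1,\dots,b_J\sim\nu$ and $c_1=0$, compute
$$c_{j+1}=\operatorname{proj}\Big(c_j-\frac{M}{L\sqrt{dJ}}V(b_j)\log\frac{w^{c_j}(b_j)}{z(b_j)}\Big),\qquad w_{ao}=\frac1J\sum_{j=1}^Jw^{c_j}, \tag{4}$$
where proj is the projection onto the Euclidean ball of radius $M$.

The samples are drawn once, independently for each pair $(i,o)$, and are shared by all prefixes. The required values of $\nu_i$, $V_i$ and $w_\emptyset$ at these samples are stored. Each later forecast is represented by its list $(c_j)$. Thus $\hat P$ is an explicit model.

## 4. Main Results

### 4.1 Coverage and Incoherence

**Definition 1 (Coverage).** A distribution $Q$ is *$K$-covered* by $P_0$ if $Q(x)\le KP_0(x)$ for all $x$.

For example, $P=(1-\delta)Q+\delta E$ covers $Q$ with $K=1/(1-\delta)$, for every distribution $E$. A tilted source $P\propto Qe^{\varphi}$ covers $Q$ with $K=e^{2\max|\varphi|}$, for every function $\varphi$. If a separate covering reference is available, the target is unrestricted.

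Coverage imposes no condition on the singular values or transitions of $Q$. It nevertheless supplies the incoherence that the lifted matrices need.

**Lemma 1.** *Fix a $K$-covered distribution $Q$ of rank at most $r$, and put $g=Q/\mu$. With probability at least $0.99$, for all $i<n$ and all $F$,*
$$|\langle g,F\rangle|\le rKN\,\|F\|_{(i)}+5R\sqrt{r/N}\,\|F\|. \tag{5}$$

### 4.2 Theoretical Guarantees

**Theorem 1.** *Let $P$ and $P_0$ be arbitrary distributions on $\Sigma^n$. Suppose that the set $\mathcal Q$ of distributions of rank at most $r$ that are $K$-covered by $P_0$ is nonempty. SHaR uses $\mathrm{poly}(n,q,r,K,1/\epsilon)$ time and conditional queries and, with probability at least $0.95$, returns an explicit model satisfying*
$$\mathrm{TV}(P,\hat P)\le\min_{Q\in\mathcal Q}\mathrm{TV}(P,Q)+4\epsilon.$$

The output need not have rank $r$. Rescaling $\epsilon$ gives the result for contamination.

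**Corollary 1.** *Let $P=(1-\delta)Q+\delta E$, where $Q$ has rank at most $r$, $E$ is arbitrary, and $\delta$ is unknown. From conditional queries to $P$ alone, in time $\mathrm{poly}(n,q,r,1/\epsilon)$, one obtains with probability at least $0.95$ an explicit model satisfying*
$$\mathrm{TV}(P,\hat P)\le\delta+\epsilon,\qquad \mathrm{TV}(Q,\hat P)\le2\delta+\epsilon.$$

Indeed, the claim is trivial if $\delta>1-\epsilon$. Otherwise Theorem 1 applies with $P_0=P$ and $K=1/\epsilon$, and $\mathrm{TV}(P,Q)\le\delta$.

The second bound has the optimal order in $\delta$. Already for $n=1$, the Bernoulli$(\delta)$ law is a $\delta$-contamination both of itself and of the point mass at $0$. Any output is at distance at least $\delta/2$ from one of the two.

## 5. Agnostic Learning of Automata

A related task is to predict an arbitrary labeling as well as the best small automaton. Let $\mathcal C_k$ be the class of functions $\Sigma^n\to\{\pm1\}$ of rank at most $k$. It contains deterministic automata with $k$ states, whose Hankel matrices have at most $k$ distinct rows. It also contains decision trees with $k$ leaves, since each leaf contributes rank one.

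**Theorem 2.** *Let $D$ be an unknown distribution of rank at most $r$, given by conditional queries. Let $F:\Sigma^n\to\{\pm1\}$ be arbitrary, given by membership queries. In time $\mathrm{poly}(n,q,r,k,1/\epsilon)$, with probability at least $0.9$, one can find a classifier that uses no queries and has error at most*
$$\min_{F^\star\in\mathcal C_k}\Pr_D[F^\star\ne F]+\epsilon.$$

This extends the theorem of Gopalan et al. (2008) from decision trees to automata, and from the uniform distribution to unknown HMMs.

*Proof.* Let $F^\star$ attain the minimum, denoted opt, and put $\lambda=\epsilon/4$. Append a label $y\in\{\pm1\}$, encoded by two symbols of $\Sigma$, and define
$$P(x,y)=D(x)\frac{1+\lambda yF(x)}2,\qquad Q(x,y)=D(x)\frac{1+\lambda yF^\star(x)}2.$$
Queries to $P$ can be simulated. Furthermore, $Q\le3P$, the rank of $Q$ is at most $r(k+1)$, and $\mathrm{TV}(P,Q)=\lambda\,\mathrm{opt}$. Theorem 1 yields $\mathrm{TV}(P,\hat P)\le\lambda(\mathrm{opt}+\lambda)$.

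Put $\hat D(x)=\sum_y\hat P(x,y)$, which is positive, and $\hat B(x)=\sum_yy\hat P(x,y)$. Let $G$ be $\hat B/(\lambda\hat D)$ clipped to $[-1,1]$. The quantity $e(x)=\sum_y|P(x,y)-\hat P(x,y)|$ bounds both $|D-\hat D|$ and $|\lambda D-F\hat B|$. Wherever $FG<1$, we have $F\hat B\le\lambda\hat DFG$, so
$$e\ge\lambda D-\lambda\hat DFG\ge\lambda D(1-FG)-\lambda e.$$
The bound $(1+\lambda)e\ge\lambda D(1-FG)$ also holds where $FG=1$. Summing over $x$ gives
$$\tfrac12\mathbb E_D(1-FG)\le(1+\lambda)(\mathrm{opt}+\lambda)\le\mathrm{opt}+3\lambda.$$
The left side is the mean error of thresholding $G$ at a uniform point of $[-1,1]$. Choosing the best threshold on $O(\lambda^{-2})$ fresh examples loses at most another $\lambda$, with probability $0.95$. ∎

## 6. Conclusions

Low-rank Hankel structure can be exploited in polynomial time even when a constant fraction of the source is arbitrary, with no conditioning assumption on the model. Two limitations remain. The polynomial has large degree, and we make no claim of practicality. In addition, coverage is used essentially. If an adversary also *deletes* part of the support of $Q$ and no covering reference is available, Theorem 1 gives no comparison with $Q$. We leave that case open.

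## Appendix: Proof of Theorem 1

"With high probability" means that any failure probability $\gamma$ is attainable at a cost polynomial in $\log(1/\gamma)$. In particular, we can afford union bounds over all strings.

### A.1 Proof of Lemma 1

Any finite family of vectors with span of dimension at most $r$ contains at most $r$ members that express every member with coefficients in $[-1,1]$. To see this, take a basis of maximum volume and apply Cramer's rule.

Fix $i$ and put $\rho_a=Q(a\,\cdot)/P_0(a)$. These vectors span at most $r$ dimensions and satisfy $0\le\rho_a\le KP_0(\cdot|a)$. Call $a$ *good* if $\rho_a\le KN\nu_i$.

Among $N+1$ independent prefixes, all but at most $r$ have their vector bounded pointwise by the sum of the other $N$ vectors. By exchangeability, the expected $P_0$-mass of bad prefixes is at most $r/(N+1)$. By Markov's inequality, with probability at least $0.99$ this mass is at most $100nr/N$ at every cut.

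Since $g\le nK$ and $Q\le KP_0$,
$$\|g1_{\rm bad}\|^2=\sum_xQ(x)g(x)1_{\rm bad}(x)\le100n^2K^2r/N.$$
Cauchy–Schwarz gives the second term of (5).

On good rows, write $\rho_a=\sum_{k\le r}u_k(a)\rho_{a_k}$, with every $a_k$ good and $|u_k|\le1$. Set $u_k=0$ on bad rows. Then
$$\langle g1_{\rm good},F\rangle=\sum_k\mathbb E_{\pi_i}\Big[u_k(a)F(ab)\frac{\rho_{a_k}(b)}{\nu_i(b)}\Big],$$
which is at most $rKN\|F\|_{(i)}$ in absolute value. ∎

### A.2 Computing the Regression Coefficients

Let $\Phi_a\theta=\theta\cdot\phi_a$. On row $a$, the step (2) applies $\Phi_a(\Phi_a^*\Phi_a+I)^{-1}\Phi_a^*$, a self-adjoint operator with spectrum in $[0,1]$. This fact, and comparison with $\theta=0$, give
$$\|f_i\|_a^2+\|f_{i+1}-f_i\|_a^2\le\|f_{i+1}\|_a^2,\qquad|\theta(a)|\le\|f_{i+1}\|_a. \tag{6}$$
Because $\|F\|_a^2=\sum_o\mu(o|a)\|F\|_{ao}^2$, induction yields
$$|\theta(a)|\le\|f_{i+1}\|_a\le\|f_j\|_a\qquad(a\in\Sigma^i,\ i<j\le n). \tag{7}$$

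Each $\theta(a)$ depends on all $q$ vectors $\theta(ao)$. The next lemma replaces this exponential recursion by random paths.

**Lemma 2.** *Suppose $|f|\le R$, and that $f$ and $v_i,\dots,v_{n-1}$ can be evaluated. For any $a\in\Sigma^i$, one can estimate $\theta(a)$ to accuracy $\alpha$ with high probability, using $\mathrm{poly}(n,q,N,m,R,1/\alpha)$ operations and evaluations.*

*Proof.* For a complete string $x$, use the scalars $\phi_x=1$ and $\theta(x)=f(x)$. The normal equations read $\theta(a)=\sum_o\mu(o|a)A_{a,o}\theta(ao)$, where
$$A_{a,o}=\big(I+\mathbb E_{\mu(\cdot|a)}\phi_a\phi_a^\top\big)^{-1}\,\mathbb E_{b\sim\mu(\cdot|ao)}\big[\phi_a(ob)\phi_{ao}(b)^\top\big].$$
Write $A_j=A_{x_{\le j},x_{j+1}}$ and $B_{i,j}=A_i\cdots A_{j-1}$. For $x\sim\mu$ conditioned on the prefix $a$,
$$\theta(a)=\mathbb E[B_{i,n}f(x)].$$

We claim that
$$\mathbb E\|B_{i,j}\|_{\rm F}^2\le m^2\qquad(i\le j\le n). \tag{8}$$
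This is clear for $j=i$. Otherwise, assign arbitrary vectors $\vartheta(a')$ to the prefixes of length $j$, and continue the sweep from $f_j(a'b)=\vartheta(a')\cdot\phi_{a'}(b)$. By (7),
$$\big|\mathbb E[B_{i,j}\vartheta(x_{\le j})]\big|\le\sqrt m\,\big(\mathbb E|\vartheta(x_{\le j})|^2\big)^{1/2}.$$
An operator into $\mathbb R^m$ of norm at most $\sqrt m$ has Hilbert–Schmidt norm at most $m$. This proves (8).

The expectations defining $A_{a,o}$ involve bounded variables. The matrix being inverted is at least $I$, and so is its empirical version. We can therefore estimate each $A_{a,o}$ to operator norm accuracy $\zeta$, storing the estimate on first use. With high probability the entire implicit table is accurate. Condition on this table.

For the estimated products,
$$\tilde B_{i,n}-B_{i,n}=\sum_{j=i}^{n-1}B_{i,j}(\tilde A_j-A_j)\tilde B_{j+1,n}.$$
Let $\beta$ be the maximum of $(\mathbb E|\tilde B_{k,n}-B_{k,n}|^2)^{1/2}$ over all $k\ge i$ and all conditioning prefixes of length $k$. Conditioning the $j$th term on $x_{\le j+1}$ and using (8), we obtain $\beta\le nm\zeta(m+\beta)$. Hence $\beta\le2nm^2\zeta$ whenever $nm\zeta\le1/2$.

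The estimator $\tilde B_{i,n}f(x)$ has bias at most $R\beta$ and second moment at most $R^2(m+\beta)^2$. An inverse-polynomial $\zeta$ and a coordinatewise median of means finish the proof. ∎

### A.3 Constructing the Dictionaries

**Lemma 3.** *Suppose $|f|\le R$. Using $\mathrm{poly}(n,q,N,R,1/\tau)$ operations and evaluations of $f$, one can construct dictionaries of size $m=\mathrm{poly}(n,R,1/\tau)$ and a function $\tilde f$ such that, with high probability,*
$$\|f_{i+1}-f_i\|_{(i)}\le\tau\quad(0\le i<n),\qquad\max_x|\tilde f(x)-f_0(x)|\le\tau.$$
*Afterwards the dictionaries and $\tilde f$ can be evaluated in polynomial time without calling $f$.*

*Proof.* Put $S=\sqrt nR$, $\sigma=\tau^2/(64S)$ and $m=\lceil2n^2R^2/\sigma^2\rceil$. We treat the cuts in decreasing order. At cut $i$, start from the zero dictionary and fill its entries one at a time.

Let $\Delta=f_{i+1}-f_i$ be the current residual. By (6), (7) and $\pi_i\le n\mu$,
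$$|\Delta|\le2R\sqrt m,\qquad\mathbb E_{\pi_i}\Delta^2\le S^2.$$
For $v$ with values in $[-1,1]$, define
$$\operatorname{cor}(v)=\mathbb E_{a\sim P_0}\big|\mathbb E_{b\sim\nu_i}\Delta(ab)v(b)\big|.$$
By Lemma 2 and sampling, $\operatorname{cor}(v)$ can be estimated to any inverse-polynomial accuracy.

*Progress.* Let $\Psi$ be the minimum value in (2), averaged over $a\sim\mu$. Then $0\le\Psi\le R^2$. Add $v$ to the dictionary and optimize only its coefficient. The value on row $a$ decreases by at least $\frac12\langle\Delta,\omega_iv\rangle_a^2$, where
$$\langle\Delta,\omega_iv\rangle_a=\frac{P_0(a)}{n\mu(a)}\,\mathbb E_{b\sim\nu_i}\Delta(ab)v(b).$$
By Jensen's inequality, $\Psi$ decreases by at least $\operatorname{cor}(v)^2/(2n^2)$. Thus at most $m$ entries with $\operatorname{cor}(v)\ge\sigma$ can be added.

*Finding an entry.* Draw polynomially many prefixes $a_1,\dots,a_k\sim P_0$. Estimate the coefficients $\theta(a_j)$ and $\theta(a_jo)$ by Lemma 2. This gives functions $\tilde\Delta_j$ uniformly within $\sigma/2$ of $\Delta(a_j\,\cdot)$. With independent standard Gaussians $\gamma_j$, form the candidate
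$$v(b)=\operatorname{sign}\sum_j\gamma_j\tilde\Delta_j(b). \tag{9}$$

Suppose $\|\Delta\|_{(i)}>\tau$. Then some $u:\Sigma^i\to\{\pm1\}$ makes $y(b)=\mathbb E_{a\sim P_0}u(a)\Delta(ab)$ satisfy $\mathbb E_{\nu_i}|y|>\tau$. Define
$$\hat y=\frac1k\sum_ju(a_j)\tilde\Delta_j,\qquad\hat c=\Big(\frac1k\sum_j\tilde\Delta_j^2\Big)^{1/2}.$$
By Hoeffding's inequality, with high probability $\max_b|\hat y-y|\le\sigma$ and $\mathbb E_{\nu_i}\hat c\le2S$. In particular, $\mathbb E_{\nu_i}|\hat y|\ge\tau/2$.

Put $X=\mathbb E_{\nu_i}[\hat yv]$ and $\Gamma=k^{-1/2}\sum_j\gamma_ju(a_j)$. The standard Gaussian $\Gamma$ has correlation $\hat y(b)/\hat c(b)$ with the sum in (9). With the convention $0/0=0$, Cauchy–Schwarz gives
$$\mathbb E[\Gamma X]=\sqrt{\frac2\pi}\ \mathbb E_{\nu_i}\frac{\hat y^2}{\hat c}\ge\sqrt{\frac2\pi}\ \frac{(\tau/2)^2}{2S}=8\sigma\sqrt{\frac2\pi}.$$
Hence $\mathbb EX^2\ge40\sigma^2$. Since $|X|\le2S$, we have $|X|\ge4\sigma$ with probability at least $6\sigma^2/S^2$. In that event,
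$$\operatorname{cor}(v)\ge|\mathbb E_{\nu_i}yv|\ge3\sigma.$$

Accordingly, generate polynomially many candidates and estimate each correlation to accuracy $\sigma$. If some estimate is at least $2\sigma$, add that candidate and repeat. Otherwise move to the next cut. With high probability, every added entry has correlation at least $\sigma$, and we move on only when $\|\Delta\|_{(i)}\le\tau$.

Finally, define $\tilde f$ from $f_0$ by replacing $\theta(\emptyset)$ with an estimate of accuracy $\tau/\sqrt m$.

*Evaluation cost.* Store the prefixes, Gaussians and estimated coefficients used in (9). At $i=n-1$ these include the values $f(a_jo)$. To evaluate $v_i(ob)$, first evaluate the whole vector $v_{i+1}(b)$ once. Then compute the entries of $v_i(ob)$ in their order of creation. Each uses only stored numbers, values of $\omega_i$ and $\omega_{i+1}$, and entries already computed. The costs therefore add across cuts, and $f$ is never called. ∎

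In particular, evaluating $h_{t+1}$ does not call $h_t$. Algorithm 1 thus runs in polynomial time.

### A.4 The Outer Iteration

Define the convex loss
$$\ell(h)=\tfrac12\|\mu h-P\|_1+\tfrac12|\mathbb E_\mu h-1|,$$
and let $\bar h=\frac1T\sum_{t\le T}h_t$, so that $Z=\mu\bar h$.

**Lemma 4.** *Assume that (5) holds and that all estimates in Algorithm 1 succeed. Then $\ell(\bar h)\le\mathrm{TV}(P,Q)+3\eta$. Moreover, at every cut $i<n$ there are vectors $c(a)$ with $|c(a)|\le R$ and*
$$\sum_{a,b}\big|Z(ab)-P_0(a)\nu_i(b)\,c(a)\cdot V_i(b)\big|\le\xi. \tag{10}$$

*Proof.* Let $g=Q/\mu$, so that $\ell(g)=\mathrm{TV}(P,Q)$. In round $t$, put $\Delta_i=f_{i+1}-f_i$ and $D_t=\sum_i\|\Delta_i\|^2$. Since $\|\Delta_i\|\le R$, inequality (5) and our choices of $N$ and $\tau$ give $|\langle g,\Delta_i\rangle|\le\eta^2/(2n)$. By (6),
$$\|f_i-g\|^2\le\|f_{i+1}-g\|^2-\|\Delta_i\|^2+\eta^2/n. \tag{11}$$
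The distance between $P$ and $Q$ does not appear in (11).

The definition of $\psi_t$ gives $|\psi_t|\le1$ and $\langle\psi_t,h_t-g\rangle\ge\ell(h_t)-\ell(g)-\eta$. Hence
$$\|f_n-g\|^2\le\|h_t-g\|^2-2\eta(\ell(h_t)-\ell(g))+3\eta^2.$$
Since $\|f_0-g\|\le2R$, replacing $f_0$ by $\tilde f$ adds at most $5R\tau\le\eta^2$ to the squared distance from $g$. Clipping does not increase this distance, by coverage. Summing (11) over the cuts therefore yields
$$\|h_{t+1}-g\|^2\le\|h_t-g\|^2-2\eta(\ell(h_t)-\ell(g))-D_t+5\eta^2.$$
Average over $t$, using $\|g\|^2\le R$ and convexity:
$$2\eta(\ell(\bar h)-\ell(g))+\frac1T\sum_tD_t\le6\eta^2.$$
This proves the first claim. As $\ell\ge0$ and $\ell(g)\le1$, it also gives $\frac1T\sum_tD_t\le8\eta$.

In round $t$ we have $\|h_t-f_i\|\le\eta+\sqrt{nD_t}$. If $\bar f_i$ is the average of $f_i$ over the rounds, then
$$\|Z-\mu\bar f_i\|_1\le\|\bar h-\bar f_i\|\le\eta+\sqrt{8n\eta}\le\xi.$$
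By (3), this is (10), where $c(a)$ concatenates the vectors $\theta(a)/(nT)$ from all rounds. Its norm is bounded by (7). ∎

### A.5 Accuracy of the Filter

The next lemma adapts the relative entropy argument of Liu and Moitra (2025). Its error depends only logarithmically on the dictionary size. This matters because $d$ grows polynomially as $\xi$ decreases.

**Lemma 5.** *Suppose that $0\le Z\le KP_0$, that (10) holds, and that $s=\|Z\|_1\ge\epsilon/2$. Put $\bar Z=Z/s$. For a suitable $J=\mathrm{poly}(n,q,H,L,1/\xi)$, with high probability,*
$$\mathrm{KL}(\bar Z\,\|\,\hat P)\le11nL\xi/\epsilon.$$

*Proof.* Let $Z(a)=\sum_bZ(ab)$. Set $c^*(a)=P_0(a)c(a)/Z(a)$ if $Z(a)\ge\xi P_0(a)$, and $c^*(a)=0$ otherwise. Then $|c^*(a)|\le M$. For $Z(a)>0$, define
$$e(a)=\big\|\bar Z(\cdot|a)-\nu_i\,c^*(a)\cdot V_i\big\|_1.$$
Rows of the first kind contribute at most $\xi$ to $\sum_aZ(a)e(a)$, by (10). The remaining rows have $e(a)=1$ and total $Z$-mass at most $\xi$. Thus at every cut,
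$$\mathbb E_{a\sim\bar Z}\,e(a)\le2\xi/s. \tag{12}$$

*Sampling errors.* Every forecast satisfies $\xi\nu_i\le w_a\le H\nu_i$. The samples used at a prefix are independent of its forecast. By Hoeffding's inequality, with high probability,
$$e^{-\xi}\le\tilde W_a(o)/W_a(o)\le e^{\xi}\qquad\text{for all }a,o. \tag{13}$$

In an update, $\xi\nu\le z\le2H/\xi$, while (1) gives $\nu\ge(\kappa/2)^n$. Consequently $\Lambda_j=\log(w^{c_j}/z)$ satisfies $|\Lambda_j|\le L$.

The recursion (4) is online gradient descent on a ball of radius $M$, with gradients of norm at most $L\sqrt d$. The regret bound of Zinkevich (2003) states that
$$\sum_j(c_j-c^*(ao))\cdot V(b_j)\Lambda_j(b_j)\le HL\sqrt J.$$
Each summand is bounded in absolute value by $2HL$. Put $y_j=\nu\,c_j\cdot V$ and $y^*=\nu\,c^*(ao)\cdot V$. By Azuma's inequality, with high probability, for all $a,o$,
$$\frac1J\sum_j\sum_b(y_j-y^*)\Lambda_j\le\xi. \tag{14}$$

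*One update.* Wherever $y_j\ne w^{c_j}$, we have $y_j<w^{c_j}=\xi\nu\le z$, and hence $\Lambda_j\le0$. Therefore
$$\sum_by_j\Lambda_j\ge\sum_bw^{c_j}\log\frac{w^{c_j}}z\ge\|w^{c_j}\|_1-\|z\|_1.$$
By (13), $\|z\|_1\le e^\xi+\xi\le1+3\xi$. Combining these facts with (14) and concavity of the logarithm gives
$$\mathbb E_{b\sim\bar Z(\cdot|ao)}\log\frac{w_{ao}(b)}{z(b)}\ge\|w_{ao}\|_1-1-4\xi-Le(ao)\ge\log\|w_{ao}\|_1-4\xi-Le(ao). \tag{15}$$

*Telescoping.* Define $Y_i(ab)=\hat P(a)w_a(b)/\|w_a\|_1$ for $i<n$, and $Y_n=\hat P$. For $i+1<n$, the bound (13) and the definition of $z$ give
$$\frac{Y_{i+1}(aob)}{Y_i(aob)}\ge e^{-\xi}\,\frac{w_{ao}(b)}{\|w_{ao}\|_1\,z(b)}.$$
By (12) and (15),
$$\mathbb E_{\bar Z}\log(Y_i/Y_{i+1})\le5\xi+2L\xi/s.$$
At the last position, (13) gives $Y_{n-1}/Y_n\le e^{2\xi}$. At the first, $\bar Z/Y_0\le1+\xi/s$. Summing,
$$\mathrm{KL}(\bar Z\,\|\,\hat P)\le\xi/s+n(5\xi+2L\xi/s)\le11nL\xi/\epsilon.\qquad∎$$

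### A.6 Completing the Proof

With high probability, all entries of the implicit tables in (1) are accurate. Condition on these tables. Then $P'(o|a)\ge P(o|a)/(1+\epsilon/n)$, so $P'\ge e^{-\epsilon}P$ and $\mathrm{TV}(P,P')\le\epsilon$. Likewise $P_0'\ge P_0/2$, so doubling $K$ preserves coverage.

Let $Q$ attain the minimum in Theorem 1. We show that
$$\mathrm{TV}(P',\hat P)\le\mathrm{TV}(P',Q)+2\epsilon. \tag{16}$$
We may assume $\mathrm{TV}(P',Q)\le1-\epsilon$. Since $\ell(\bar h)\ge|s-1|$, Lemma 4 gives $s\ge\epsilon-3\eta\ge\epsilon/2$. It also gives
$$\mathrm{TV}(P',\bar Z)\le\tfrac12\|P'-Z\|_1+\tfrac12|s-1|\le\mathrm{TV}(P',Q)+3\eta.$$

The quantities $H$, $1/\xi$ and $1/\kappa$ are bounded by fixed polynomials in $1/\eta$. Hence $L=O(n\log(1/\eta))$, and the bound in Lemma 5 is $O(n^{5/2}\epsilon^{-1}\sqrt\eta\log(1/\eta))$. For a sufficiently large absolute constant $C$, this is at most $2\epsilon^2$. Pinsker's inequality gives $\mathrm{TV}(\bar Z,\hat P)\le\epsilon$, which proves (16). Replacing $P'$ by $P$ on both sides costs another $2\epsilon$.

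Allot failure probability $0.01$ to each of the tables, Lemma 1, the estimates in Algorithm 1, and the filter. All parameters and costs are polynomial in $n,q,r,K$ and $1/\epsilon$. ∎
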